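\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{mathpazo}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\congestion}{\operatorname{cong}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\far}{\operatorname{far}}
\newcommand{\dset}{\mathcal{D}}
\newcommand{\rset}{\mathcal{R}}
\newcommand{\E}{\mathbb{E}}
\begin{document}

\begin{titlepage}
\title{Flow Sparsifiers of Quality $1+\eps$ and Almost-Linear Size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\thispagestyle{empty}

\begin{abstract}
Let $G$ be a graph with $k$ terminals. A \emph{flow sparsifier of quality $q$} is a graph with the same terminals, and possibly some Steiner nodes, in which every multicommodity demand on the terminals has the same congestion as in $G$ up to a factor $q$. Suppose that all edge capacities are at least $1$, and let $C$ be the total capacity at the terminals. The best published construction of constant quality for general graphs, due to Chuzhoy (STOC 2012), has quality $68+\eps$ and $C^{O(\log\log C)}$ vertices.

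We prove that, for every fixed $\eps>0$, every graph has a flow sparsifier of quality $1+\eps$ with $C^{1+o(1)}$ vertices and edges. The exponent is optimal. For unweighted graphs whose terminals have bounded degree, the size is $k^{1+o(1)}$. The sparsifier is not a contraction of $G$. We spread most of the capacity of $G$ over overlapping subgraphs, attach each of them through a constant number of vertices, and replace it by a network of constant size.
\end{abstract}
\end{titlepage}

\tableofcontents
\newpage

\section{Introduction}

In many routing and partitioning problems only a few vertices of a large network send or receive traffic. Vertex sparsification asks whether such a network can be replaced, once and for all, by a small one that looks the same from those vertices.

We consider the version of this question for multicommodity flows \cite{Moi09,LM10}. A graph $G$ with edge capacities and a set $T$ of $k$ \emph{terminals} is given. A graph $H$ containing $T$ is a \emph{flow sparsifier of quality $q$} if every demand on $T$ has the same congestion in $G$ and in $H$ up to a factor $q$.\footnote{See Section~\ref{sec:prelim} for the definition.} The non-terminals of $H$ are its \emph{Steiner nodes}. Without Steiner nodes one can achieve quality $O(\log k/\log\log k)$ \cite{LM10,CLLM10,EGK14,MM16}, and quality $\Omega(\sqrt{\log k/\log\log k})$ is sometimes unavoidable \cite{MM16}. This leads to the following question.
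\[
\emph{How large must a flow sparsifier be if its quality is to be constant, or close to $1$?}
\]

The main positive answer for general graphs is due to Chuzhoy \cite{Chu12}. Assume that all capacities are at least $1$, and let $C$ be the total capacity at the terminals, so that $C=k$ for an unweighted graph with terminals of degree one. Chuzhoy obtained quality $68+\eps$ with $C^{O(\log\log C)}$ vertices. Her sparsifiers, like most others, are \emph{contraction-based}: they arise from $G$ by merging sets of vertices.

Later work on general graphs has mostly found obstacles. Exact sparsifiers of six-terminal graphs can need unbounded size \cite{KM23}, and so can contraction-based sparsifiers of quality $1+10^{-18}$ \cite{CT24}. Most recently, Chen, Tan and Yang \cite{CTY26} considered whether $\tilde O(k)$ Steiner nodes suffice for constant quality. They proved that contraction-based sparsifiers with $k\cdot 2^{(\log k)^{\Omega(1)}}$ vertices, and convex combinations of them, can be forced to have quality $\Omega((\log k)^{0.3})$. Their instances have $C=k^{1+o(1)}$. For graphs of this kind, the published bounds thus leave room for any size from almost linear to superpolynomial.

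\subsection{Our results}

We show that almost-linear size is enough, and that it is enough for quality arbitrarily close to $1$.

\begin{theorem}\label{thm:main}
For all $\eps,\delta>0$ there is a constant $A=A(\eps,\delta)$ such that the following holds. Every graph with edge capacities at least $1$ and terminal capacity $C$ has a flow sparsifier of quality $1+\eps$ with at most $A\cdot C^{1+\delta}$ vertices and edges.
\end{theorem}

For fixed $\eps$ the size is therefore $C^{1+o(1)}$. The exponent cannot be lowered, since a sparsifier contains all terminals and we may have $C=k$. For every graph with $C=k^{1+o(1)}$, and in particular for every unweighted graph whose terminals have bounded degree, we get quality $1+\eps$ with $k^{1+o(1)}$ vertices and edges. So on such graphs the size threshold in \cite{CTY26} cannot be raised to $k^{1+\Omega(1)}$, for any fixed quality above $1$, in a lower bound that applies to all sparsifiers.

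\textbf{Remark.} Theorem~\ref{thm:main} is an existence statement. One step uses compactness, so the constant $A$, and hence the $o(1)$ term, is not explicit. We do not decide whether the factor $C^{o(1)}$ can be made polylogarithmic. As in \cite{Chu12}, the size depends on $C$, and we claim no bound in terms of $k$ alone for arbitrary capacities.

\subsection{Technical Overview}

By linear programming duality, a graph is determined, as far as flows are concerned, by the minimum cost of extending each metric on the terminals to all vertices. The cost of a metric $d$ is $\sum_e c(e)d(e)$. We first explain how to compress $G$ for one metric, and then how to serve all metrics at once.

\paragraph{One metric: rooms with few ports.}
Fix edge lengths of total cost $1$, and regard the cost as a measure on the vertices. Since capacities are at least $1$, a ball of radius $r$ has measure at least $r/2$. As the radius goes from $C^{-1-\delta}$ to $C^{-1}$, the measure of a ball therefore grows by a factor of at most $2C^{1+\delta}$. This range contains $\delta\log C$ doubling scales. So at a typical scale $r$, the metric around a typical vertex looks like a space of dimension $O(1/\delta)$, whatever the graph is.

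In bounded dimension we can use portals, as in geometric approximation schemes \cite{Aro98,Tal04}. We cut the graph at random into pieces of diameter $O(r)$, which we call \emph{rooms}. Each cut edge is redirected to a \emph{port} within distance $O(\eta r)$. A room needs only a constant number of ports, and the redirection is cheap if $\eta$ is a small constant. The cut edges have total capacity $O(C^{1+\delta})$. The edges at the terminals can be redirected too, because $r\le 1/C$.

\paragraph{All metrics: a fractional cover, sampled room by room.}
Redirecting an edge means routing its capacity to a port, which puts a load on $G$. The minimax theorem gives a distribution on families of rooms whose expected load is a tiny fraction of the capacity of every edge. This use of duality follows \cite{Moi09,LM10,Rac08,EGK14}.

The distribution may have a huge support. Sampling whole families from it is too expensive: a room with boundary capacity $\beta$ can put load $\beta$ on a single edge, so about $\beta$ samples are needed, and each sample may contain $C^{1+\delta}$ rooms. Instead we sample individual rooms, each with probability proportional to its weight times its boundary capacity. This is importance sampling in the spirit of \cite{BK15,AGK14}, and it keeps only $O(C^{1+\delta}\log C)$ rooms.

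\paragraph{Replacing the rooms.}
A room is now a network with a constant number of terminals. We may change its behavior by a small additive error relative to its boundary capacity, because the ports are close to each other and the error can be paid for by a little more load. Up to such an error there are only finitely many behaviors. So every room can be replaced by a network of constant size, much as protrusions are replaced in kernelization \cite{BFL16}. This is the step that goes beyond contraction.

\paragraph{The base.}
The sampled rooms overlap arbitrarily and do not cover the vertices exactly. We attach them to a \emph{base}, a copy of $G$ whose capacities are scaled down by a tiny constant. The base carries the redirected flow and whatever the rooms miss. It accounts for so little of the cost that we may lose a large constant factor in compressing it.

To compress it we partition it into \emph{hubs}, sets that can be contracted to one of their own vertices at bounded cost. They are close relatives of Chuzhoy's good routers \cite{Chu12}. We take a partition that minimizes the sum of the $(1+\delta)$-th powers of the boundary capacities. If a part were not a hub, balls in a violating metric would cover it more cheaply. With a large exponent in place of $1+\delta$, the same argument gives a preprocessing step that loses a factor $1+\eps$ and leaves $C^{O_\eps(1)}$ vertices. We need this for a union bound.

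\subsection{Related Work}

\paragraph{Other flow sparsifiers.}
Andoni, Gupta and Krauthgamer \cite{AGK14} gave $(1+\eps)$-quality flow sparsifiers of size polynomial in $k/\eps$ for quasi-bipartite graphs. For general graphs they gave a data structure whose size depends only on $k$ and $\eps$. The lower bounds of \cite{KM23,CT24} use unbounded terminal capacity, so they do not conflict with our results.

\paragraph{Cut sparsifiers.}
A flow sparsifier preserves the minimum cut of every bipartition of the terminals, with the same quality. Exact cut sparsifiers of size $2^{2^k}$ go back to \cite{HKNR98}. In terms of $C$, size $O(C^3)$ was obtained with quality $3+\eps$ by Chuzhoy \cite{Chu12}, and exactly, for unweighted graphs, by Kratsch and Wahlstr\"om \cite{KW20}. Networks of quasi-polynomial size that preserve multicuts are constructed in \cite{Wah22,ESW26}.

\paragraph{Decompositions.}
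Our random partition is that of Calinescu, Karloff and Rabani \cite{CKR05}, analyzed through local volume growth as in \cite{FRT04,MN07}. Decompositions into sets with well-connected boundaries go back to \cite{Rac02,CKS05}. Bansal, Jambulapati and Saranurak \cite{BJS26} recently improved flow-expander decompositions by clustering the dual metric at a radius chosen for each vertex from the growth of its balls, and our proof for hubs does something similar. The uncrossing step in that proof comes from min-max partitioning \cite{ST04,BFK14}. We compare two graphs through the earthmover distance, as in \cite{CKNZ04}.

\section{Preliminaries}\label{sec:prelim}

Graphs are undirected and have non-negative edge capacities. Parallel edges may be merged by adding their capacities. For vertex sets $S,S'$, we write $E(S)$ for the edges inside $S$, $E(S,S')$ for the edges between $S$ and $S'$, and $\out(S)$ for the edges with exactly one endpoint in $S$. Functions on vertices or edges are extended to sets by summation. The \emph{terminal capacity} of a graph is $\sum_{t\in T}c(\out(\{t\}))$.

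The input graph $G=(V,E,c)$ has capacities at least $1$, a set $T$ of $k\ge2$ terminals, and terminal capacity $C$. We assume that it is connected, since components can be treated separately. Thus $2\le k\le C$.

\paragraph{Demands and sparsifiers.}
A \emph{demand} $\dset$ assigns a number $\dset_{s,t}\ge0$ to each pair of terminals. Its congestion $\congestion_G(\dset)$ is the least $x$ such that all pairs can simultaneously send their demands, fractionally, with at most $x\cdot c(e)$ units on each edge $e$. A graph $H$ containing $T$ is a \emph{flow sparsifier of quality $q$} if, for every demand $\dset$,
\[
\congestion_H(\dset)\le\congestion_G(\dset)\le q\cdot\congestion_H(\dset).
\]

\paragraph{Metric extensions.}
Metrics are allowed to put distinct points at distance zero. For an edge $e=uv$ we write $d(e)=d(u,v)$. For a metric $d$ on $V$ and a metric $D$ on $T$, define
\[
\cost_G(d)=\sum_{e\in E}c(e)d(e),\qquad \ext_G(D)=\min\{\cost_G(d): d|_T=D\}.
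\]
We use the same notation for all graphs with terminals. Contracting a set of non-terminals cannot decrease $\ext$, because a metric on the contracted graph pulls back to one of the same cost. The next facts are standard.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[label=(\alph*)]
\item If $\ext_G(D)\le\ext_H(D)\le q\cdot\ext_G(D)$ for all $D$, then $H$ is a flow sparsifier of $G$ of quality $q$.
\item The function $\ext_G$ is positively homogeneous, subadditive and monotone.
\item Let $H=H'\cup N$, where $H'$ contains $T$, and $H'$ and $N$ share a non-empty set $Z$ of vertices and no edges. Regard $Z$ as the terminal set of $N$. Then every metric $d$ on $V(H')$ extends to $V(H)$, and the cheapest extension costs $\cost_{H'}(d)+\ext_N(d|_Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By linear programming duality (see \cite{LM10,MM16}), $\congestion_G(\dset)$ is the least $x$ such that $\sum_{\{s,t\}}\dset_{s,t}D(s,t)\le x\cdot\ext_G(D)$ for all $D$. The same holds for $H$.

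(b) Extensions can be scaled and added. Now let $D\le D'$, and let $d'$ extend $D'$. Give terminal pairs the length $D$ and all other pairs the length $d'$. The resulting shortest-path metric extends $D$ and is at most $d'$.

(c) Two metrics $d,d'$ that agree on $Z$ can be glued. The distance between $x\in V(H')$ and $y\in V(N)$ is $\min_{z\in Z}(d(x,z)+d'(z,y))$.
\end{proof}

\paragraph{The length measure.}
Consider a connected graph with capacities at least $1$ and edge lengths $\ell\ge0$, and let $L=\sum_e c(e)\ell(e)$. Let $B(v,r)$ be the closed ball of radius $r$ around $v$ in the shortest-path metric. The \emph{length measure} is $\mu(v)=\frac12\sum_{e\ni v}c(e)\ell(e)$. It has total mass $L$, and
\begin{equation}\label{eq:ball}
\mu(B(v,r))\ge\min\{r/2,L\}.
\end{equation}
Indeed, unless the ball contains all vertices, some path from $v$ leaves it. Up to its first vertex outside the ball, this path has length more than $r$, and each of its edges has an endpoint in the ball.

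\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Throughout, $\eps,\delta\in(0,1]$. We construct a sparsifier of quality $(1+\eps)^2$ and size $O(C^{1+3\delta})$, where constants hidden by $O(\cdot)$ may depend on $\eps$ and $\delta$. The theorem follows by rescaling the two parameters.

\textbf{Organization of this section.} Section~\ref{sec:ingredients} states three lemmas, which are proved in Sections~\ref{sec:rooms}, \ref{sec:hubs} and~\ref{sec:gadget}. In Section~\ref{sec:sample} we choose a small set of rooms. We build the sparsifier in Section~\ref{sec:construct} and bound its quality in Section~\ref{sec:complete}.

\subsection{Rooms, hubs and gadgets}\label{sec:ingredients}

\begin{definition}
Let $K\ge1$ be an integer and $0<\gamma\le1/K$. A \emph{$(K,\gamma)$-room} $R$ consists of the following.
\begin{itemize}
\item A non-empty set $S_R\subseteq V\setminus T$. Its \emph{boundary} is $\beta_R=c(\out(S_R))\ge1$.
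\item A map $\pi_R:S_R\to V$ whose image $Z_R$ has at most $K$ vertices, called \emph{ports}, and a distinguished port $z_R$.
\item A choice of simple paths in $G$. For each edge $uv\in\out(S_R)$ with $u\in S_R$, one path carries $c(uv)$ units from $u$ to $\pi_R(u)$. For each port $z\ne z_R$, one path carries $\gamma\beta_R$ units from $z_R$ to $z$.
\end{itemize}
The \emph{load} $f_R(e)$ is the total amount that these paths carry on the edge $e$.
\end{definition}

The paths may leave $S_R$, and the ports need not lie in $S_R$. There are finitely many rooms, and $f_R(e)\le2\beta_R$ for all $e$. Whenever we sum over $uv\in\out(S_R)$, the endpoint in $S_R$ is $u$. By the triangle inequality, every metric $d$ on $V$ satisfies
\begin{equation}\label{eq:load}
\sum_{uv\in\out(S_R)}c(uv)\,d(u,\pi_R(u))+\gamma\beta_R\sum_{z\in Z_R}d(z_R,z)\le\sum_{e\in E}f_R(e)\,d(e).
\end{equation}

The first lemma is the heart of the proof.

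\begin{lemma}\label{lem:rooms}
For all $\xi,\delta\in(0,1]$ there are constants $K,\gamma,C_0$ such that, if $C\ge C_0$, then the $(K,\gamma)$-rooms of $G$ can be given weights $\lambda_R\ge0$ with the following properties.
\begin{enumerate}[label=(R\arabic*)]
\item $1-\xi\le\sum_{R:\,v\in S_R}\lambda_R\le1$ for every non-terminal $v$.
\item $\sum_R\lambda_R\beta_R\le4C^{1+\delta}$.
\item $\sum_R\lambda_Rf_R(e)\le\xi\, c(e)$ for every edge $e$.
\end{enumerate}
\end{lemma}

For the second lemma, let $a\ge0$ be weights on the non-terminals. For $S\subseteq V\setminus T$ and $u\in S$, put
\[
b_S(u)=a(u)+c(E(\{u\},V\setminus S)),\qquad \partial(S)=\sum_{u\in S}b_S(u)=a(S)+c(\out(S)).
\]

\begin{definition}
A set $S\subseteq V\setminus T$ is a \emph{$q$-hub} with respect to $a$ if, for every metric $d$ on $V$, there is a \emph{center} $m\in S$ with
$\sum_{u\in S}b_S(u)\,d(u,m)\le q\sum_{e\in E(S)}c(e)\,d(e)$.
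\end{definition}

\begin{lemma}\label{lem:hubs}
Let $\eps,\delta\in(0,1]$. For suitable constants $p(\eps)$ and $q(\delta)\ge1$, each of the pairs
\[
(q,p)=(1+\eps,\ p(\eps))\qquad\text{and}\qquad(q,p)=(q(\delta),\ 1+\delta)
\]
has the following property. For every $G$ and all weights $a$, the set $V\setminus T$ has a partition into $q$-hubs with $\sum_S\partial(S)\le(C+a(V\setminus T))^p$.
\end{lemma}

We record what happens when such a partition is contracted. Every part has $\partial(S)\ge1$, and every edge has capacity at least $1$. So at most $C+\sum_S\partial(S)$ vertices remain, and at most that many edges. Given a metric $d$, let $m(u)$ be the center of the hub containing $u$, and let $m(t)=t$ for terminals. Then
\begin{equation}\label{eq:move}
\sum_{uv\in E}c(uv)\,d(m(u),m(v))+\sum_{u\notin T}a(u)\,d(u,m(u))\le q\cdot\cost_G(d).
\end{equation}
To see this, note that edges inside a hub contribute nothing to the left side. For every other edge we have $d(m(u),m(v))\le d(m(u),u)+d(u,v)+d(v,m(v))$. Now add up the inequalities that define the centers.

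The third lemma replaces a network with few terminals by a small one, up to an additive error.

\begin{lemma}\label{lem:gadget}
For all $K$ and $\gamma>0$ there is a constant $g$ such that the following holds. Let $N$ be a graph with arbitrary capacities, a set $Z$ of at most $K$ terminals, and terminal capacity $\beta>0$. Let $z_0\in Z$. Then some graph $N'$ with terminal set $Z$ and at most $g$ vertices and edges satisfies, for all metrics $D$ on $Z$,
\[
\ext_N(D)\le\ext_{N'}(D)\le\ext_N(D)+\gamma\beta\sum_{z\in Z}D(z_0,z).
\]
\end{lemma}

\subsection{Choosing few rooms}\label{sec:sample}

Let $q=q(\delta)$ be as in Lemma~\ref{lem:hubs}, and put $\xi=\eps/(8q)$. Let $K,\gamma,C_0$ be the constants that Lemma~\ref{lem:rooms} provides for $\xi$ and $\delta$. Put $M=4C^{1+\delta}$.

\paragraph{Preprocessing.}
Apply Lemma~\ref{lem:hubs} with $a=0$ and the pair $(1+\eps,p(\eps))$, and contract the hubs. By \eqref{eq:move}, this increases $\ext$ by a factor of at most $1+\eps$. The new graph is connected, has capacities at least $1$, and has the same terminal capacity. It has $n\le C+C^{p(\eps)}$ vertices. From now on $G$ denotes this graph, with parallel edges merged. If $C<C_0$ it has constant size and we are done, so assume $C\ge C_0$.

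\begin{claim}\label{clm:sample}
There is a set $\rset$ of $O(M\log C)$ rooms, with weights $w_R>0$, such that
\begin{enumerate}[label=(S\arabic*)]
\item $1-3\xi\le\sum_{R\in\rset:\,v\in S_R}w_R\le1$ for every non-terminal $v$;
\item $\sum_{R\in\rset}w_R\beta_R\le4M$;
\item $\sum_{R\in\rset}w_Rf_R(e)\le2\xi\, c(e)$ for every edge $e$.
\end{enumerate}
\end{claim}

\begin{proof}
Take the weights $\lambda_R$ of Lemma~\ref{lem:rooms}, and let $\Lambda=6\xi^{-2}\ln(8n^2)=O(\log C)$. Keep each room independently with probability $\alpha_R=\min\{1,\Lambda\lambda_R\beta_R\}$. Give a kept room the weight $\lambda'_R=\lambda_R/\alpha_R$, and give the other rooms weight $0$.

Consider the sums $\sum_{R:\,v\in S_R}\lambda'_R$ for non-terminals $v$, and $\sum_R\lambda'_Rf_R(e)/c(e)$ for edges $e$. There are at most $n^2$ of them, and each has expectation at most $1$. Rooms with $\alpha_R=1$ contribute deterministically. For the other rooms $\lambda'_R\le1/(\Lambda\beta_R)$, so their terms lie in $[0,2/\Lambda]$. By the Chernoff bound, a given sum differs from its expectation by more than $\xi$ with probability at most $2\exp(-\xi^2\Lambda/6)=1/(4n^2)$.

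By (R2) and Markov's inequality, each of the events ``more than $4\Lambda M$ rooms are kept'' and ``$\sum_R\lambda'_R\beta_R>4M$'' has probability at most $1/4$. So some outcome avoids all the bad events. For this outcome set $w_R=\lambda'_R/(1+\xi)$, and note that $(1-2\xi)/(1+\xi)\ge1-3\xi$.
\end{proof}

In the rest of this section, sums over rooms range over $\rset$. For an edge $e=uv$, let
\[
x_e=1-\sum_{R:\,u,v\in S_R}w_R\in[0,1]
\]
be the fraction of $e$ that lies in no room. Call $e$ \emph{exposed} if $x_e>4\xi$. If an exposed edge $e$ has a non-terminal endpoint, then (S1) at that endpoint gives $\sum_{R:\,e\in\out(S_R)}w_R\ge x_e-3\xi>\xi$. By (S2), the exposed edges therefore have total capacity at most $C+4M/\xi\le5M/\xi$. Their number obeys the same bound.

\subsection{Construction of the sparsifier}\label{sec:construct}

We define three graphs $H_1,H_2,H$, all with terminal set $T$. The graph $H_1$ is the union of three parts.
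\begin{itemize}
\item The \emph{base} has vertex set $V$ and contains each edge $e\in E$ with capacity $6\xi\, c(e)$.
\item Each exposed edge $e$ is added a second time, with capacity $x_ec(e)$.
\item Each room $R$ contributes a graph $N_R$, which consists of the base vertices $Z_R$ and a new vertex $u_R$ for each $u\in S_R$. An edge $uv\in E(S_R)$ gives an edge $u_Rv_R$ of capacity $w_Rc(uv)$. An edge $uv\in\out(S_R)$ gives an edge from $u_R$ to $\pi_R(u)$ of capacity $w_Rc(uv)$.
\end{itemize}

With $Z_R$ as its terminals, $N_R$ has terminal capacity $w_R\beta_R$. We obtain $H_2$ from $H_1$ by replacing each $N_R$ with the graph $N'_R$ of Lemma~\ref{lem:gadget}, applied with $z_0=z_R$.

Finally, give each non-terminal $u\in V$ the weight
\begin{equation}\label{eq:weights}
a(u)=\frac1{6\xi}\bigg(\sum_{e\ni u\text{ exposed}}c(e)+\sum_{R:\,u\in Z_R}2w_R\beta_R\bigg).
\end{equation}
The total weight is at most $(10M/\xi+8KM)/(6\xi)=O(M)$. Apply Lemma~\ref{lem:hubs} to $G$ with these weights and the pair $(q,1+\delta)$. We obtain $H$ from $H_2$ by contracting each of the resulting hubs in the base.

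The contracted base has $O(M^{1+\delta})$ vertices and edges. There are $O(M)$ exposed edges and $O(M\log C)$ graphs $N'_R$, each of constant size. Since $(1+\delta)^2\le1+3\delta$, the graph $H$ has $O(C^{1+3\delta})$ vertices and edges.

\subsection{Completing the proof of Theorem~\ref{thm:main}}\label{sec:complete}

\begin{claim}\label{clm:lower}
$\ext_G(D)\le\ext_H(D)$ for every metric $D$ on $T$.
\end{claim}

\begin{proof}
By Lemmas~\ref{lem:basic}(c) and~\ref{lem:gadget} we have $\ext_{H_1}\le\ext_{H_2}$, and $\ext_{H_2}\le\ext_H$ because $H$ is a contraction of $H_2$. It remains to compare $G$ with $H_1$.

Let $d$ be a metric on $V(H_1)$ extending $D$. For $v\in V$, let $P_v$ be the probability distribution on $V(H_1)$ that puts mass $w_R$ on $v_R$ for each room with $v\in S_R$, and puts the remaining mass on the base vertex $v$. It is well defined by (S1). Let $W(u,v)$ be the earthmover distance between $P_u$ and $P_v$, that is, the least $d$-cost of transporting one to the other. Then $W$ is a metric on $V$. It extends $D$, because $P_t$ is concentrated on $t$ for every terminal $t$.

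For an edge $e=uv$, transport $P_u$ to $P_v$ as follows. For each room containing both endpoints, move mass $w_R$ from $u_R$ to $v_R$. For each room containing only $u$, move mass $w_R$ from $u_R$ to $\pi_R(u)$, and from there to $u$. The base vertex $u$ now holds mass $x_e$, which we move to $v$. For each room containing only $v$, move mass $w_R$ from $v$ to $\pi_R(v)$, and from there to $v_R$. Multiplying by $c(e)$ and summing over the edges gives
\[
\cost_G(W)\le\sum_R\cost_{N_R}(d)+\sum_ex_ec(e)d(e)+\sum_Rw_R\sum_{uv\in\out(S_R)}c(uv)\,d(u,\pi_R(u)).
\]
In the second term, the edges that are not exposed contribute at most $4\xi\cost_G(d|_V)$. By \eqref{eq:load} and (S3), the third term is at most $2\xi\cost_G(d|_V)$. Together these are at most the cost of the base. Hence $\cost_G(W)\le\cost_{H_1}(d)$.
\end{proof}

\begin{claim}\label{clm:upper}
$\ext_H(D)\le(1+\eps)\ext_G(D)$ for every metric $D$ on $T$.
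\end{claim}

\begin{proof}
Let $d$ be a cheapest extension of $D$ in $G$, and let $m(\cdot)$ be the centers of the hubs for $d$. Put $d'(u,v)=d(m(u),m(v))$ and $s(u)=d(u,m(u))$. The metric $d'$ extends $D$ and vanishes inside each hub, and $s$ vanishes on $T$. Extend $d'$ optimally to each $N'_R$ by Lemma~\ref{lem:basic}(c). The result defines a metric on $V(H)$, so
\begin{equation}\label{eq:upper}
\ext_H(D)\le6\xi\cost_G(d')+\sum_{e\text{ exposed}}x_ec(e)d'(e)+\sum_R\ext_{N'_R}(d'|_{Z_R}).
\end{equation}
For an exposed edge $e=uv$ we have $x_ec(e)d'(e)\le x_ec(e)d(e)+c(e)(s(u)+s(v))$.

For a room $R$, we extend $d'|_{Z_R}$ to $N_R$ by placing each $u_R$ at the point $u$ and each port $z$ at the point $m(z)$ of the metric space $(V,d)$. By Lemma~\ref{lem:gadget} and the triangle inequality,
\begin{align*}
\frac{\ext_{N'_R}(d'|_{Z_R})}{w_R}
&\le\sum_{e\in E(S_R)}c(e)d(e)+\sum_{uv\in\out(S_R)}c(uv)\big(d(u,\pi_R(u))+s(\pi_R(u))\big)\\
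&\qquad+\gamma\beta_R\sum_{z\in Z_R\setminus\{z_R\}}\big(d(z_R,z)+s(z_R)+s(z)\big)\\
&\le\sum_{e\in E(S_R)}c(e)d(e)+\sum_{e\in E}f_R(e)d(e)+2\beta_R\sum_{z\in Z_R}s(z).
\end{align*}
The last step uses \eqref{eq:load} and $\gamma K\le1$.

Substitute these bounds into \eqref{eq:upper}. The edges inside rooms contribute $\sum_e(1-x_e)c(e)d(e)$, which together with the terms $x_ec(e)d(e)$ is at most $\cost_G(d)$. By (S3), the loads contribute at most $2\xi\cost_G(d)$. By \eqref{eq:weights}, the terms involving $s$ add up to $6\xi\sum_{u\notin T}a(u)s(u)$. Using \eqref{eq:move}, we conclude that
\[
\ext_H(D)\le(1+2\xi)\cost_G(d)+6\xi\Big(\cost_G(d')+\sum_{u\notin T}a(u)s(u)\Big)\le(1+2\xi+6\xi q)\cost_G(d).
\]
Finally, $2\xi+6\xi q\le8\xi q=\eps$.
\end{proof}

The preprocessing costs another factor $1+\eps$. By Lemma~\ref{lem:basic}(a), $H$ is a flow sparsifier of the original graph of quality $(1+\eps)^2$. This proves Theorem~\ref{thm:main}. \qed

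\section{Proof of Lemma~\ref{lem:rooms}}\label{sec:rooms}

For $0<\eta\le1/8$, put
\[
\sigma=4/\eta,\qquad K=\big\lceil\sigma^{96/(\xi\delta)}\big\rceil,\qquad\gamma=\eta/(3K),\qquad C_0=\sigma^{1/\delta}.
\]
The quantity $\eta\ln K$ tends to $0$ with $\eta$. We fix $\eta$ so small that
\begin{equation}\label{eq:eta}
33\,\eta\,(1+\ln K)\le\xi/2.
\end{equation}
A \emph{layout} is a family of $(K,\gamma)$-rooms whose sets $S_R$ are pairwise disjoint. A random layout is \emph{admissible} if it covers each non-terminal with probability at least $1-\xi$ and satisfies $\E\sum_R\beta_R\le4C^{1+\delta}$. The main step is the following statement about a single length function.

\begin{lemma}\label{lem:onemetric}
Let $C\ge C_0$. For all lengths $\ell\ge0$ with $\sum_ec(e)\ell(e)=1$, there is an admissible random layout with $\E\sum_R\sum_ef_R(e)\ell(e)\le\xi$.
\end{lemma}

We first show that this implies Lemma~\ref{lem:rooms}. There are finitely many layouts, so the admissible distributions form a polytope. The expectation in Lemma~\ref{lem:onemetric} is bilinear in the distribution and in $\ell$. By the minimax theorem, one admissible distribution satisfies the bound for all $\ell$. Let $\lambda_R$ be the probability that $R$ belongs to the layout. Then (R1) and (R2) follow from disjointness and admissibility. For (R3), take $\ell$ equal to $1/c(e)$ on $e$ and $0$ elsewhere.

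\textbf{Organization of this section.} The rest of the section proves Lemma~\ref{lem:onemetric}. Fix $\ell$, let $d$ be its shortest-path metric, and let $\mu$ be its length measure, so that $\mu(V)=1$. We recall a random partition in Section~\ref{sec:ckr}, build the rooms in Section~\ref{sec:build}, and bound their boundaries and loads in Section~\ref{sec:bound}.

\subsection{A random partition}\label{sec:ckr}

The following claim is essentially in \cite{CKR05,FRT04,MN07}. We include the short proof.

\begin{claim}\label{clm:ckr}
For every $r>0$ there is a random partition of $V$ into clusters of diameter at most $2r$ that separates any two vertices $u,v$ with probability at most
\[
\frac{4\,d(u,v)}{r}\bigg(1+\ln\frac{\mu(B(u,2r))}{\mu(B(u,r/4))}\bigg).
\]
\end{claim}

\begin{proof}
Give each vertex $y$ with $\mu(y)>0$ an independent exponential arrival time of rate $\mu(y)$. Choose $\rho$ uniformly in $[r/2,r]$. Assign each vertex $u$ to the earliest vertex of $B(u,\rho)$, which exists by \eqref{eq:ball}. A cluster consists of the vertices with the same assignment.

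Let $t=d(u,v)$. The bound is trivial if $t>r/4$. Otherwise, let $h(x)=\ln\mu(B(u,x))$. If the earliest vertex of $B(u,\rho+t)$ lies in $B(u,\rho-t)$, then both $u$ and $v$ are assigned to it. Given $\rho$, this fails with probability $1-e^{h(\rho-t)-h(\rho+t)}\le h(\rho+t)-h(\rho-t)$. As $h$ is non-decreasing,
\[
\frac2r\int_{r/2}^r\big(h(\rho+t)-h(\rho-t)\big)\,\mathrm{d}\rho\le\frac{4t}r\big(h(r+t)-h(r/2-t)\big)\le\frac{4t}r\big(h(2r)-h(r/4)\big).\qedhere
\]
\end{proof}

\subsection{Constructing the rooms}\label{sec:build}

\paragraph{A random scale.}
Let $J=\lfloor\delta\ln C/\ln\sigma\rfloor$. Since $C\ge C_0$, we have $J\ge1$, and hence $J\ge\delta\ln C/(2\ln\sigma)$. Put $\rho_j=\sigma^{-j}/C$. Choose $j$ uniformly in $\{0,\dots,J-1\}$ and let $r=\rho_j/4$. Then
\[
4r=\rho_j\le C^{-1}\qquad\text{and}\qquad\eta r=\rho_{j+1}\ge C^{-1-\delta}.
\]
Call a vertex $v$ \emph{good} if $\mu(B(v,4r))\le K\cdot\mu(B(v,\eta r))$, and let $U$ be the set of good vertices. For every $v$, telescoping and \eqref{eq:ball} give
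\[
\sum_{i=0}^{J-1}\ln\frac{\mu(B(v,\rho_i))}{\mu(B(v,\rho_{i+1}))}\le\ln(2C^{1+\delta})\le3\ln C.
\]
At most $3\ln C/\ln K$ of the terms exceed $\ln K$. Therefore
\begin{equation}\label{eq:bad}
\Pr[v\notin U]\le\frac{6\ln\sigma}{\delta\ln K}\le\frac\xi{16}\quad\text{for every }v,\qquad\text{and so}\qquad\E\,\mu(V\setminus U)\le\frac\xi{16}.
\end{equation}

\paragraph{Rooms and ports.}
If $U$ is empty, take the empty layout. Otherwise choose $\tau$ uniformly in $[0,\eta r]$, and let $U^+=\{v:d(v,U)\le\tau\}$. Independently, take the partition of Claim~\ref{clm:ckr} for $r$. The sets $S_R$ are the non-empty intersections of its clusters with $U^+\setminus T$. By \eqref{eq:bad}, each non-terminal is covered with probability at least $1-\xi$.

Let $Z$ be a maximal subset of $U$ with pairwise distances greater than $2\eta r$. For $u\in S_R$, let $\pi_R(u)$ be a nearest vertex of $Z$, so that $d(u,\pi_R(u))\le3\eta r$. Choose $z_R$ arbitrarily among the ports, and use shortest paths throughout.

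We check that a room has at most $K$ ports. Any two of its ports are within distance $2r+6\eta r\le3r$. The balls $B(z,\eta r)$ for $z\in Z_R$ are disjoint and have positive measure. Let $z^*$ be the port whose ball has the least measure. All these balls lie in $B(z^*,4r)$, and $z^*$ is good. So there are at most $K$ of them.

The distance bounds also give
\begin{equation}\label{eq:roomcost}
\sum_ef_R(e)\ell(e)\le3\eta r\,\beta_R+K\cdot\gamma\beta_R\cdot3r=4\eta r\,\beta_R.
\end{equation}

\subsection{Completing the proof of Lemma~\ref{lem:onemetric}}\label{sec:bound}

Condition on $j$, which determines $r$ and $U$. The sum $\sum_R\beta_R$ is the total capacity of the ordered pairs $(u,v)$ such that $uv$ is an edge, $u$ lies in a room, and $v$ does not lie in the same room. Every such pair is of one of three types.
\begin{enumerate}
\item The vertex $v$ is a terminal. These pairs have total capacity at most $C$.
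\item We have $u\in U^+$ and $v\notin U^+$. This requires $v\notin U$, and it has probability at most $\ell(uv)/(\eta r)$ over the choice of $\tau$. The expected total capacity is at most $2\mu(V\setminus U)/(\eta r)$.
\item We have $u\in U^+$, and the partition separates $u$ from $v$. Here some good vertex $u'$ is within distance $\eta r$ of $u$. Since $2\eta\le1/4$,
\[
\mu(B(u,2r))\le\mu(B(u',4r))\le K\mu(B(u',\eta r))\le K\mu(B(u,r/4)).
\]
By Claim~\ref{clm:ckr}, the expected total capacity is at most $8(1+\ln K)/r$.
\end{enumerate}
Hence
\[
\E\Big[\sum_R\beta_R\ \Big|\ j\Big]\le C+\frac{2\mu(V\setminus U)+8\eta(1+\ln K)}{\eta r}.
\]
By \eqref{eq:eta} the numerator is at most $3$, and $\eta r\ge C^{-1-\delta}$. So the right side is at most $4C^{1+\delta}$, and the layout is admissible. Now multiply the displayed bound by $4\eta r$ and average over $j$. Using \eqref{eq:roomcost}, $4rC\le1$, \eqref{eq:bad} and \eqref{eq:eta}, we get
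\[
\E\sum_R\sum_ef_R(e)\ell(e)\le\eta+8\,\E\,\mu(V\setminus U)+32\eta(1+\ln K)\le\xi.
\]
This proves Lemma~\ref{lem:onemetric}, and with it Lemma~\ref{lem:rooms}. \qed

\section{Proof of Lemma~\ref{lem:hubs}}\label{sec:hubs}

The exponent $p$ will be greater than $1$ in both cases. Take a partition of $V\setminus T$ that minimizes $\sum_S\partial(S)^p$. Every part has $\partial(S)\ge1$, so comparing with the trivial partition gives
\[
\sum_S\partial(S)\le\sum_S\partial(S)^p\le\partial(V\setminus T)^p\le(C+a(V\setminus T))^p.
\]
We show that every part is a $q$-hub. Fix a part $S$, and write $b=\partial(S)$ and $b(u)=b_S(u)$.

\subsection{Covers by balls}

\begin{claim}\label{clm:cover}
Every finite family of subsets $X\subseteq S$ that covers $S$ satisfies $\sum_X(\partial(X)/b)^p\ge1$.
\end{claim}

\begin{proof}
Cut functions satisfy $\partial(X\setminus Y)+\partial(Y\setminus X)\le\partial(X)+\partial(Y)$, and adding the weights $a$ preserves this inequality. So if two members $X,Y$ intersect, we can replace $X$ by $X\setminus Y$, or $Y$ by $Y\setminus X$, without increasing the value of $\partial$ on the replaced set. The family remains a cover and its total cardinality drops. We end with a partition of $S$, and the claim follows from minimality.
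\end{proof}

In particular $G[S]$ is connected. Otherwise its components would violate the claim, since their values of $\partial$ are positive and add up to $b$.

Suppose that $S$ is not a $q$-hub, and let $d$ be a metric for which it has no center. We may replace $d$ on $S$ by the shortest-path metric of $G[S]$ with edge lengths $d(e)$, as this keeps the edge lengths and does not decrease distances. From now on, balls and the length measure $\mu$ refer to $G[S]$. Let $L=\sum_{e\in E(S)}c(e)d(e)$. Then $L>0$, since otherwise all distances are zero and every vertex is a center. We scale $d$ so that $L=hb$, where the constant $h>0$ is chosen below.

For a vertex $v\in S$ and the ball $B=B(v,r)$, put $\far(r)=\sum_{u\in S\setminus B}b(u)$ and $\cut(r)=c(E(B,S\setminus B))$. Then
\begin{equation}\label{eq:sides}
\partial(B)=b-\far(r)+\cut(r),\qquad\partial(S\setminus B)=\far(r)+\cut(r).
\end{equation}
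Since $v$ is not a center, and an edge $e$ is cut for a range of radii of length at most $d(e)$,
\begin{equation}\label{eq:sweep}
\int_0^\infty\far(r)\,\mathrm{d}r=\sum_{u\in S}b(u)\,d(u,v)>qL,\qquad\int_0^\infty\cut(r)\,\mathrm{d}r\le L.
\end{equation}

Define the measure $\nu(u)=(\mu(u)+b(u))/b$, of total mass $1+h$. Let $0<s\le1$. Every edge cut at a radius below $s$ has an endpoint in $B(v,s)$, so $\int_{s/2}^s\cut(r)\,\mathrm{d}r\le2\mu(B(v,s))$. Hence
\begin{equation}\label{eq:grow}
\text{some }r\in[s/2,s]\text{ satisfies}\quad\partial(B(v,r))/b\le4\,\nu(B(v,s))/s.
\end{equation}

Given a threshold $\theta>0$, call $v$ \emph{light} if $\nu(B(v,1/4))<\theta$, and \emph{heavy} otherwise.

\begin{claim}\label{clm:light}
Let $\zeta\in(0,1]$ and suppose that $(1+h)\,4^{8/\zeta}\,\theta^\zeta\le1/5$. Then the light vertices can be covered by finitely many sets $X\subseteq S$ with $\sum_X(\partial(X)/b)^{1+\zeta}<1/2$.
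\end{claim}

\begin{proof}
Put $s_i=4^{-i}$ and $\theta_i=4^{-4i/\zeta}\,\theta$. The \emph{level} of $v$ is the least $i\ge0$ with $\nu(B(v,s_i/4))\ge\theta_i$. It exists by \eqref{eq:ball}, because $\theta_i/s_i\to0$. Light vertices have level at least $1$.

Fix $i\ge1$, and take a maximal set of level-$i$ vertices with pairwise distances greater than $s_i/2$. Their balls of radius $s_i/4$ are disjoint, so there are at most $(1+h)/\theta_i$ of them. Each such vertex $v$ has $\nu(B(v,s_i))<\theta_{i-1}=4^{4/\zeta}\theta_i$, by the minimality of its level. By \eqref{eq:grow} it has a ball $X$ of radius at least $s_i/2$ with $\partial(X)/b\le4^{1+i+4/\zeta}\,\theta_i$. These balls cover all vertices of level $i$. Since $1+\zeta\le2$, they contribute at most
\[
(1+h)\,4^{2+2i+8/\zeta}\,\theta_i^\zeta=(1+h)\,4^{8/\zeta}\,\theta^\zeta\cdot16^{1-i}
\]
to the sum. Adding over $i\ge1$ gives at most $\frac15\cdot\frac{16}{15}<\frac12$.
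\end{proof}

\subsection{The case $q=1+\eps$}

Put $h=3/\eps$ and $\theta=4^{-8}/(5(1+h))$. Choose $p=p(\eps)\ge2$ so large that
\[
(1-\eps/6)^p<\min\Big\{\frac\eps6,\ \frac{\theta}{2(1+h)}\Big\}.
\]
Fix $v\in S$. By \eqref{eq:sweep},
\[
\int_0^\infty\big((1-\eps/3)\far(r)-\cut(r)\big)\,\mathrm{d}r>\big((1-\eps/3)(1+\eps)-1\big)L\ge\eps L/3=b.
\]
The radii $r\le1$ contribute at most $b$. So some $r>1$ has $\cut(r)<(1-\eps/3)\far(r)$. Let $B=B(v,r)$ and $t=\far(r)/b>0$. By \eqref{eq:sides},
\[
\partial(B)/b\le1-\eps t/3\qquad\text{and}\qquad\partial(S\setminus B)/b\le2t(1-\eps/6).
\]
If $t\le1/2$, the $p$-th powers of these two quantities add up to at most $1-\eps t/3+2t(1-\eps/6)^p<1$, contrary to Claim~\ref{clm:cover}. So $t>1/2$. We have shown that every vertex has a ball $B$ of radius greater than $1$ with $\partial(B)/b\le1-\eps/6$.

A maximal set of heavy vertices with pairwise distances greater than $1/2$ has at most $(1+h)/\theta$ members. Their balls $B$ cover all heavy vertices and contribute less than $1/2$ to $\sum_X(\partial(X)/b)^p$. Cover the light vertices by Claim~\ref{clm:light} with $\zeta=1$. Each set in that cover has $\partial(X)/b<1$, and $p\ge2$, so these sets also contribute less than $1/2$. This contradicts Claim~\ref{clm:cover}.

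\subsection{The case $p=1+\delta$}

Put
\[
\theta=\big(10\cdot4^{8/\delta}\big)^{-1/\delta},\qquad h=\theta/2,\qquad\alpha=\delta/10,\qquad q=q(\delta)=4/(\alpha\theta).
\]
Claim~\ref{clm:light} applies with $\zeta=\delta$. By Claim~\ref{clm:cover}, some vertex $v$ must therefore be heavy. Since $\mu(S)=\theta b/2$, the ball $B(v,1/4)$ has $b(\cdot)$-weight at least $\theta b/2$.

We have $qL\ge b$, so \eqref{eq:sweep} gives $\int_{1/4}^\infty\far(r)\,\mathrm{d}r>qL/2$. Hence some $r\ge1/4$ has $\cut(r)<2\far(r)/q$. Let $B=B(v,r)$, and define $t\in(0,1/2]$ by $tb=\min\{\far(r),\,b-\far(r)\}$. As $b-\far(r)\ge\theta b/2$, we have $tb\ge\theta\far(r)/2$, and so $\cut(r)\le\alpha tb$. By \eqref{eq:sides}, the cover $\{B,S\setminus B\}$ has $\sum_X(\partial(X)/b)^p$ at most
\[
\big((1+\alpha)t\big)^{1+\delta}+\big(1-(1-\alpha)t\big)^{1+\delta}\le(1+\alpha)^2\,2^{-\delta}\,t+1-(1-\alpha)t<1.
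\]
The last inequality holds because $(1+\alpha)^2/(1-\alpha)\le e^{4\alpha}<2^\delta$. This again contradicts Claim~\ref{clm:cover}, and Lemma~\ref{lem:hubs} is proved. \qed

\section{Proof of Lemma~\ref{lem:gadget}}\label{sec:gadget}

It suffices to treat each size of $Z$ separately, so fix $Z$. By scaling the capacities we may assume that $\beta=1$. Write $\|D\|$ for the largest distance in a metric $D$ on $Z$, and let $\mathcal M$ be the compact set of metrics with $\|D\|\le1$.

Let $N$ be any graph with terminal set $Z$ and terminal capacity $1$. Placing all non-terminals at one terminal shows that $0\le\ext_N(D)\le\|D\|$. Suppose that two metrics $D,D'$ differ by at most $t$ on every pair. Then $D\le D'+tD_1$, where $D_1$ puts all distinct terminals at distance $1$. By Lemma~\ref{lem:basic}(b), $\ext_N(D)\le\ext_N(D')+t$.

The functions $\ext_N$, over all such $N$, are thus uniformly bounded and $1$-Lipschitz on $\mathcal M$. By the Arzel\`a--Ascoli theorem they form a totally bounded set in the supremum norm. So there is a finite list of such graphs, depending only on $|Z|$ and $\gamma$, with the following property. For every $N$, some $N_0$ on the list has $|\ext_N-\ext_{N_0}|\le\gamma/2$ on $\mathcal M$. By homogeneity and the triangle inequality, every metric $D$ then satisfies
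\[
|\ext_N(D)-\ext_{N_0}(D)|\le\frac\gamma2\|D\|\le\frac\gamma2\sum_{z\in Z}D(z_0,z).
\]
Let $N'$ be $N_0$ together with an edge of capacity $\gamma/2$ from $z_0$ to each other terminal. Then $\ext_{N'}(D)=\ext_{N_0}(D)+\frac\gamma2\sum_{z\in Z}D(z_0,z)$, which gives both inequalities of the lemma. The size of $N'$ is bounded in terms of $K$ and $\gamma$, because the list is finite. \qed

\end{document}
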